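# Korn and rigidity inequalities for bodies with dislocations or cracks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two structure theorems for matrix fields that are not gradients, in every dimension $n\ge2$ and for all $1<p<\infty$. First, every field $\beta$ lies within $C\|\operatorname{dist}(\beta,SO(n))\|_{L^p}$, in $L^p$, of a field of rotations whose total variation is at most $C|\operatorname{Curl}\beta|(\Omega)$. The same holds for infinitesimal rotations. Second, the piecewise Korn inequality for cracked bodies holds with no loss of integrability and with a partition that does not depend on the displacement. This answers two questions of Friedrich.

## 1. Introduction

Korn's inequality and the rigidity estimate of Friesecke, James and Müller [FJM] compare a gradient with one constant rotation. In a body with defects the distortion is not a gradient, and the rotation can vary. We show that both estimates survive in the presence of dislocations, and Korn's in the presence of cracks, with a variable rotation whose complexity is bounded by the defects alone.

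### Dislocations

Write $(\operatorname{Curl}\beta)_{ijk}=\partial_j\beta_{ik}-\partial_k\beta_{ij}$. Neff, Pauly and Witsch [NPW] proved
$$\|\beta\|_{L^2}\le C\big(\|\operatorname{sym}\beta\|_{L^2}+\|\operatorname{Curl}\beta\|_{L^2}\big)$$
for fields with vanishing tangential trace. For dislocations, however, $\operatorname{Curl}\beta$ is only a measure. Let $K$ be $\mathfrak{so}(n)$ or $SO(n)$. The sharp known estimate is
$$\min_{R\in K}\|\beta-R\|_{L^{n/(n-1)}}\le C\big(\|\operatorname{dist}(\beta,K)\|_{L^{n/(n-1)}}+|\operatorname{Curl}\beta|(\Omega)\big).\tag{1.1}$$
For $n=2$ it is due to Garroni–Leoni–Ponsiglione [GLP] and Müller–Scardia–Zeppieri [MSZ]. Conti and Garroni [CG] proved it in all dimensions using the Bourgain–Brezis theorem [BB]. See [GS, GLV] for general linear versions.

By scaling, (1.1) fails for every larger exponent. In particular it fails for the quadratic energy in three dimensions. For larger exponents, Lauteri and Luckhaus [LL] obtained an estimate with a different power of $|\operatorname{Curl}\beta|(\Omega)$, assuming an $L^\infty$ bound on $\beta$. They also proved $|DR|\le C|\operatorname{Curl}R|$ for fields with values exactly in $SO(n)$, extending Neff and Münch [NM].

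**Theorem A.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected Lipschitz domain, let $1<p<\infty$, and let $K=\mathfrak{so}(n)$ or $K=SO(n)$. Suppose that $\beta\in L^1(\Omega;\mathbb R^{n\times n})$, that $\operatorname{dist}(\beta,K)\in L^p$, and that $\operatorname{Curl}\beta$ is a finite measure. Then there is $R\in BV(\Omega;K)$ with*
$$\|\beta-R\|_{L^p(\Omega)}\le C\|\operatorname{dist}(\beta,K)\|_{L^p(\Omega)},\qquad |DR|(\Omega)\le C|\operatorname{Curl}\beta|(\Omega),$$
*where $C=C(\Omega,p)$.*

Each bound involves only one of the two data. For $\operatorname{Curl}\beta=0$ the theorem is Korn's inequality or the estimate of [FJM], and for $\beta\in K$ it is the estimate of [NM, LL]. Together with the Sobolev inequality in $BV$ it implies (1.1). The proof does not use [BB].

### Cracks

The approximate gradient of a displacement $u\in GSBD^p(\Omega)$ is also an incompatible field. Here only the area of the crack $J_u$ is controlled, and the size of the jump is not. We write $e(u)=\operatorname{sym}\nabla u$ and refer to [D] for the space $GSBD^p$.

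If $e(u)=0$, then $u$ is piecewise rigid [CGP, F]. If $J_u$ is small, Korn's inequality holds outside a small set [CCS]. For arbitrary cracks in the plane, Friedrich [F] proved a piecewise Korn inequality that bounds the gradient in $L^p$, $p<2$, by $\|e(u)\|_{L^2}$. He left open the case $p=2$ [F, Remark 2.2(vi)] and described higher dimensions as "currently out of reach". Friedrich and Solombrino [FS] name this as the reason their theory of quasistatic crack growth is two-dimensional.

**Theorem B.** *Let $n\ge2$ and $1<p<\infty$. There is $C=C(n,p)$ with the following property. Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $J\subset\Omega$ be a Borel set with $\mathcal H^{n-1}(J\cup\partial\Omega)<\infty$. Then there is a Caccioppoli partition $(P_j)$ of $\Omega$ with*
$$\sum_j\mathcal H^{n-1}(\partial^*P_j)\le C\,\mathcal H^{n-1}(J\cup\partial\Omega)\tag{1.2}$$
*such that, for every $u\in GSBD^p(\Omega)$ with $J_u\subset J$, there are $A_j\in\mathfrak{so}(n)$ with*
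$$\sum_j\int_{P_j}|\nabla u-A_j|^p\le C\int_\Omega|e(u)|^p.\tag{1.3}$$

The full statement of [F, Theorem 2.1] follows, in all dimensions and at the critical exponent.

**Corollary C.** *Let $\Omega$ be bounded and Lipschitz, and let $u\in GSBD^p(\Omega)$. There are a partition satisfying (1.2) with $J=J_u$ and infinitesimal rigid motions $a_j$ such that $v=u-\sum_j a_j1_{P_j}$ belongs to $SBV^p\cap L^\infty$ and*
$$\|\nabla v\|_{L^p}\le C\|e(u)\|_{L^p},\qquad \|v\|_{L^\infty}\le \frac{C|\Omega|^{1-1/p}\|e(u)\|_{L^p}}{\mathcal H^{n-1}(J_u\cup\partial\Omega)}.$$

### Methods

For Theorem A we cancel dislocations of opposing orientation, from small scales to large. What survives at a given scale is locally aligned, and aligned dislocations must either spread along walls or create strain. A dichotomy between cancellation and alignment appears in [ASW, S]. We also use ideas from Wolff potentials [HW] and from thresholding in $BV$ [CDDD].

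For Theorem B we use that a line meeting the crack $N$ times has only $N-1$ bounded gaps. This bounds the cubes that are enclosed by the crack. From any other cube one sees almost half of a large ball, so at most two unrelated rigid motions can occur near it. Slicing was used for small cracks in [CCF]. Our stopping times follow the corona constructions of David and Semmes [DS] and Lerner's sparse domination [L].

**Notation.** We write $\langle g\rangle_E$ for the mean of $g$ over $E$, and put $\langle g\rangle_{q,E}=\langle|g|^q\rangle_E^{1/q}$ and $M_qg(x)=\sup_r\langle g\rangle_{q,B(x,r)}$. The operator $M_q$ is bounded on $L^p$ for $1\le q<p$. Sections 2 and 3 are independent, and their notation is local.

## 2. Proof of Theorem A

Put $\alpha=\operatorname{Curl}\beta$ and $f=\operatorname{dist}(\beta,K)$, both extended by zero. Fix $1<q<\min\{p,n/(n-1)\}$ and put $\gamma=1-n/q'>0$. For a parameter $\kappa>0$ set
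$$h(r)=(\kappa/r)^{1/(p-1)},\qquad E=\kappa|\alpha|(\Omega)+\|f\|_p^p.$$
All constants below are independent of $\kappa$. For $x\in\Omega$ let $\Omega(x,r)=\Omega\cap B(x,r)$ and
$$o(x,r)=\big\langle|\beta-\langle\beta\rangle_{\Omega(x,r)}|\big\rangle_{\Omega(x,r)},\qquad G(x)=\sup_{r>0}\min\{o(x,r),h(r)\}.$$
Since $\Omega$ is Lipschitz, $o(x,r)\lesssim o(y,s)$ whenever $B(x,r)\subset B(y,s)$ and $s\lesssim r$.

The main task is to prove $\|G\|_p^p\lesssim E$. The next lemma explains why.

### 2.1. A real-variable lemma

**Lemma 2.1.** *For any $\beta\in L^1(\Omega;\mathbb R^{n\times n})$ with $G\in L^p$ there is $V\in BV(\Omega;\mathbb R^{n\times n})$ with*
$$\kappa|DV|(\Omega)+\|\beta-V\|_p^p\lesssim\|G\|_p^p.$$

*Proof.* Truncating the entries of $\beta$ at most doubles $G$. By compactness in $BV$ we may therefore assume that $\beta$ is bounded.

Let $\rho_k=2^{-k}\operatorname{diam}\Omega$. Choose a maximal $\rho_k$-separated set $(x_i)$ in $\Omega$ and a $C/\rho_k$-Lipschitz partition of unity $(\varphi_i)$ on $\Omega$, subordinate to the balls $B(x_i,2\rho_k)$. Put $\beta_k=\sum_i\varphi_i\langle\beta\rangle_{\Omega(x_i,2\rho_k)}$. Then $\beta_0$ is constant and $\beta_k\to\beta$ in $L^1$. Taking suprema, Lipschitz constants and means over $\Omega(x,\rho_k)$, we have
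$$\sup|\beta_{k+1}-\beta_k|+\rho_k\operatorname{Lip}\beta_k+\rho_k\operatorname{Lip}\beta_{k+1}+\langle|\beta-\beta_k|\rangle\lesssim o(x,5\rho_k).\tag{2.1}$$

Define
$$Z_k=\{x\in\Omega:o(x,10\rho_k)\le h(\rho_k)\},\qquad \eta_k=\big(1-\operatorname{dist}(\cdot,Z_k)/\rho_k\big)_+,$$
and $Z_{-1}=\Omega$. Then $\eta_k\equiv1$ for large $k$. Comparison of nearby balls gives two facts.

- **(a)** If $\eta_k\not\equiv0$ on $\Omega(x,\rho_k)$, or if $k\ge1$ and $\eta_{k-1}(x)>0$, then $o(x,5\rho_k)\lesssim h(\rho_k)$. Hence also $o(x,5\rho_k)\lesssim G(x)$.
- **(b)** If $x\notin Z_k\cap Z_{k-1}$, then $G\ge c\,h(\rho_k)$ on $\Omega(x,\rho_k)$.

Let $V=\beta_0+\sum_k(1-\eta_k)(\beta_{k+1}-\beta_k)$. Summation by parts gives
$$\nabla V=-\sum_{k\ge0}(\beta_{k+1}-\beta_k)\otimes\nabla\eta_k+\sum_{k\ge1}(\eta_k-\eta_{k-1})\nabla\beta_k.$$
Both (a) and (b) apply at almost every point where a $k$-th term is nonzero. Since $\kappa h(\rho)/\rho=h(\rho)^p$ and $h(\rho_k)$ grows geometrically,
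$$\kappa|\nabla V|\lesssim\sum_k h(\rho_k)^p1_{\{G\ge ch(\rho_k)\}}\lesssim G^p.$$

Now let $b=\beta-V$. For every $j\ge0$,
$$b=\sum_{k<j}\eta_k(\beta_{k+1}-\beta_k)+\eta_j(\beta-\beta_j)+\sum_{k>j}(\eta_k-\eta_{k-1})(\beta-\beta_k).$$
We estimate the three parts on $\Omega(x,\rho_j)$. By (2.1) and (a), the first has oscillation $\lesssim\sum_{k<j}G(x)\rho_j/\rho_k\lesssim G(x)$, and the second has mean modulus $\lesssim G(x)$.

For the third, cover $\{\eta_k\ne\eta_{k-1}\}\cap\Omega(x,\rho_j)$ by balls of radius $\rho_k$ centred in this set, with bounded overlap. By (2.1), (a) and (b), the $k$-th term has $L^1$ norm at most
$$Ch(\rho_k)\,\big|\Omega(x,2\rho_j)\cap\{G\ge ch(\rho_k)\}\big|.$$
These bounds sum to at most $C\int_{\Omega(x,2\rho_j)}G$.

So the sharp maximal function of $b$ is at most $CM_1(G1_\Omega)$ almost everywhere. The Fefferman–Stein inequality on $\Omega$ [DRS] gives $\|b-\langle b\rangle_\Omega\|_p\lesssim\|G\|_p$. Replace $V$ by $V+\langle b\rangle_\Omega$. ∎

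### 2.2. Aligned dislocations form walls

For a distribution $T$ on a ball $B$ of radius $r$, put
$$[T]_B=r^{-n/q}\sup\{T(\zeta):\zeta\in C_c^\infty(B),\ \|\nabla\zeta\|_{q'}\le1\}.$$
Let $\mu$ be a measure, and let $\lambda$ be a measure with zero integral concentrated on a ball of radius $s$. Morrey's inequality gives
$$[\mu]_B\lesssim r^{1-n}|\mu|(B),\qquad[\lambda]_B\lesssim(s/r)^\gamma r^{1-n}|\lambda|(\mathbb R^n).\tag{2.2}$$
Let $\mathbb T$ be the space of 3-tensors that are antisymmetric in their last two indices.

**Lemma 2.2.** *Let $B=B(x,r)\subset\Omega$.*

*(i) There is a constant $R\in K$ with $\langle\beta-R\rangle_{q,B}\lesssim\langle f\rangle_{q,B}+[\alpha]_B$.*

*(ii) Let $\nu\ge0$ be a finite measure, let $\xi\in\mathbb T$ have norm one, and let $\delta>0$ and $0<t<1$. Then*
$$\frac{\nu(B(x,tr))}{(tr)^{n-1}}\le C_\delta\, t^{-\delta}\frac{\nu(B)}{r^{n-1}}+C_{\delta,t}\big(\langle f\rangle_{q,B}+[\alpha-\xi\nu]_B\big).$$

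*Proof.* By scaling, let $B=B_1$ be the unit ball.

(i) The regularized Poincaré operator [CM] gives a field $Y$ with $\operatorname{Curl}Y=\alpha$ in $B$ and $\|Y\|_{L^q(B)}\lesssim[\alpha]_B$. Thus $\beta-Y$ is a gradient. Apply to it Korn's inequality or geometric rigidity in $L^q$ [FJM, CDM].

(ii) Put $\theta(t)=t^{1-n}\nu(B_t)$ and $g=\langle f\rangle_{q,B}+[\alpha-\xi\nu]_B$.

If $K=\mathfrak{so}(n)$, let $S=\operatorname{sym}\beta$, so that $\|S\|_{L^1(B)}\lesssim g$. If $K=SO(n)$, rotate $\beta$ and $\xi$ so that $R=I$ in (i), and let $S=\operatorname{sym}\beta-I$. Since $1<q<2$, we have $|S|\lesssim f+|\beta-I|^q$. By (i) and (2.2),
$$\|S\|_{L^1(B)}\lesssim g+(\theta(1)+g)^q.\tag{2.3}$$

Every skew field $W$ satisfies $\nabla W=\mathcal L\operatorname{Curl}W$, where $(\mathcal Lc)_{ijk}=\frac12(c_{ikj}+c_{jik}+c_{kij})$. The map $\mathcal L:\mathbb T\to\mathfrak{so}(n)\otimes\mathbb R^n$ is onto, and both spaces have the same dimension, so it is an isomorphism. Hence some entry $w$ of $\operatorname{skew}\beta$ satisfies
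$$\nabla w=v\nu+T,\qquad |T(\psi)|\lesssim(g+\|S\|_{L^1(B)})\|\nabla\psi\|_\infty,$$
with a constant vector $v$ of length comparable to $1$.

Let $0<\varepsilon<1/100$ and take a smooth $\varphi$ with $1_{B_\varepsilon}\le\varphi\le1_{B_{2\varepsilon}}$. For $\tau\perp v$ with $|\tau|\le1/2$, put
$$\zeta=\int_0^1\varphi(\cdot-s\tau)\,ds,\qquad\psi=(\tau\cdot\nabla\zeta)v-(v\cdot\nabla\zeta)\tau.$$
Then $\operatorname{div}\psi=0$ and $\psi\cdot v=|v|^2(\varphi-\varphi(\cdot-\tau))$. Testing $\nabla w$ with $\psi$ gives
$$\nu(B_\varepsilon)\le\nu(B(\tau,2\varepsilon))+C_\varepsilon(g+\|S\|_{L^1(B)}).$$
There are at least $c\varepsilon^{1-n}$ choices of $\tau$ for which the balls $B(\tau,2\varepsilon)$ are disjoint. Averaging over them,
$$\theta(\varepsilon)\le C_0\theta(1)+C_\varepsilon(g+\|S\|_{L^1(B)}),$$
where $C_0\ge1$ is independent of $\varepsilon$. Fix $\varepsilon$ with $2C_0\le\varepsilon^{-\delta}$. In the linear case we obtain
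$$\theta(\varepsilon)\le\varepsilon^{-\delta}\theta(1)+C_\varepsilon g.\tag{2.4}$$
In the nonlinear case, (2.3) gives (2.4) whenever $\theta(1)+g\le c_\delta$, for some $c_\delta>0$.

Apply (2.4) successively on $B_{\varepsilon^j}$, $0\le j<N$. On $B_{\varepsilon^j}$ the quantity corresponding to $g$ is at most $\varepsilon^{-jn/q}g$. If every application is allowed, then
$$\theta(\varepsilon^N)\le\varepsilon^{-N\delta}\theta(1)+C_{\delta,N}\,g.$$

Otherwise $K=SO(n)$, and the first failure of the smallness condition shows that $c_\delta\le\varepsilon^{-N\delta}\theta(1)+C_{\delta,N}\,g$. Test $\alpha$ against $\xi$ times a cutoff at scale $\varepsilon^N$, and use $|\beta|\le\sqrt n+f$. This gives $\theta(\varepsilon^N)\le C+C_{\delta,N}\,g$ with $C$ independent of $N$. So in both cases
$$\theta(\varepsilon^N)\le C_\delta\varepsilon^{-N\delta}\theta(1)+C_{\delta,N}\,g.$$
Choose $N$ with $\varepsilon^{N+1}<t\le\varepsilon^N$. ∎

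### 2.3. Cancellation

**Lemma 2.3.** *Let $\mu$ be a finite $\mathbb T$-valued measure with bounded support, let $r>0$, and let $0<\varepsilon<1$. There is a measure $\mu'$ with $|\mu'|\le|\mu|$ such that:*

*(i) For each $x$ there is a unit tensor $\xi$ with $\big|\mu'-\xi|\mu'|\big|(B(x,r/4))\le\varepsilon|\mu'|(B(x,r))$.*

*(ii) $\mu-\mu'=\sum_l\lambda_l$, where each $\lambda_l$ has zero integral and is concentrated on a ball of radius $r/2$, and $\sum_l|\lambda_l|\le4\varepsilon^{-2}(|\mu|-|\mu'|)$ as measures.*

*Proof.* Consider the balls of radius $r/2$ centred on an $r/4$-dense lattice. Visit cyclically, infinitely often, those that meet the support of $\mu$. If at a visit to $B$ the current measure satisfies $|\mu(B)|<(1-\varepsilon^2/2)|\mu|(B)$, replace it on $B$ by
$$\frac{\mu(B)}{|\mu|(B)}\,|\mu|.$$
The change has zero integral, and its variation is at most $2|\mu|$ on $B$. The variation measure decreases by at least $\frac12\varepsilon^2|\mu|$ on $B$. Hence the process converges in total variation, and (ii) holds.

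The limit satisfies $|\mu'(B)|\ge(1-\varepsilon^2/2)|\mu'|(B)$ for each lattice ball $B$, because this holds after every visit to $B$. Let $\xi$ be the direction of $\mu'(B)$. Then
$$\int_B\Big|\frac{d\mu'}{d|\mu'|}-\xi\Big|^2d|\mu'|\le\varepsilon^2|\mu'|(B).$$
For each $x$, some lattice ball satisfies $B(x,r/4)\subset B\subset B(x,r)$. Cauchy–Schwarz gives (i). ∎

Let $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. Put $r_k=4\Lambda^{-k}\operatorname{diam}\Omega$ and $h_k=h(r_k)$. The constants $\Lambda\ge8$ and $\varepsilon$ are chosen below.

Fix $m\in\mathbb N$ and set $\alpha_{m+1}=\alpha$. For $k=m,\dots,0$, obtain $\alpha_k$ by restricting $\alpha_{k+1}$ to $\{d>2r_k\}$ and then applying Lemma 2.3 with $r=r_k$. Put
$$\nu_k=|\alpha_k|,\qquad\sigma_k=\nu_{k+1}-\nu_k\ge0.$$
Then $\nu_0=0$, $\nu_k=\sum_{j<k}\sigma_j$ and $\sum_{j\le m}\sigma_j=|\alpha|$. Indices now range up to $m$, and no constant depends on $m$. For $x\in\mathbb R^n$ define
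$$\theta_k(x)=\frac{\nu_k(B(x,r_k))}{r_k^{n-1}},\qquad s_k(x)=\sum_{j\ge k}\Big(\frac{r_j}{r_k}\Big)^\gamma\frac{\sigma_j(B(x,2r_k))}{r_k^{n-1}},\qquad f_k(x)=\langle f\rangle_{q,B(x,r_k)}.$$

Suppose $d(x)>r_k$. The restrictions made at steps $j>k$ do not affect $B(x,r_k/4)$, and the part removed by restriction at step $k$ is dominated by $\sigma_k$. So Lemma 2.3(ii) and (2.2) give
$$[\alpha-\alpha_k]_{B(x,r_k/4)}\le C\varepsilon^{-2}s_k(x).\tag{2.5}$$
Apply Lemma 2.2(ii) on this ball with $\nu=\nu_k$, $t=4/\Lambda$, $\delta=\frac1{2(p-1)}$, and $\xi$ from Lemma 2.3(i). Since $\nu_{k+1}=\nu_k+\sigma_k$, we obtain at $x$
$$\theta_{k+1}\le(C\Lambda^\delta+C_\Lambda\varepsilon)\theta_k+C_{\Lambda,\varepsilon}(s_k+f_k).$$
This also holds when $d(x)\le r_k$, because then $\nu_k(B(x,r_k))=0$.

Fix $\Lambda$ large and then $\varepsilon$ small, so that the coefficient of $\theta_k$ is at most $\frac14\Lambda^{1/(p-1)}$. With $c_k=\theta_k/h_k$ we have shown
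$$c_{k+1}\le\tfrac14c_k+C(s_k+f_k)/h_{k+1}\quad\text{on }\mathbb R^n.\tag{2.6}$$

### 2.4. The potential estimate

**Proposition 2.4.** $\displaystyle\sum_k\int\min\{\theta_k,h_k\}^p\,dx\lesssim E.$

*Proof.* Let $\psi(c)=\min\{c^{p-1},c^{-1/2}\}$ and $\Phi(c)=c\psi(c)=\min\{c^p,c^{1/2}\}$. For each $k$, let $\mathcal Q_k$ be a tiling of $\mathbb R^n$ by cubes of diameter $r_k/2$.

*Step 1.* We claim that
$$\int\min\{\theta_k,h_k\}^p\,dx\lesssim\kappa\int\psi(c_k)\,d\nu_k.\tag{2.7}$$
For $Q\in\mathcal Q_k$ let $a_Q=\nu_k(Q)/(h_kr_k^{n-1})$. Let $a_Q^*$ be the sum of $a_{Q'}$ over the cubes with $\operatorname{dist}(Q,Q')\le r_k$. Then $a_Q\le c_k\le a_Q^*$ on $Q$, and
$$\sum_Q\Phi(a_Q^*)\le C_1\sum_Q\Phi(a_Q)<\infty.$$
So the left side of (2.7) is at most
$$Ch_k^pr_k^n\sum_Q\Phi(a_Q)=C\kappa\sum_Q\psi(a_Q)\nu_k(Q).$$
The cubes with $a_Q\le(2C_1)^{-2}a_Q^*$ contribute at most half of this sum, since $\Phi(sc)\le s^{1/2}\Phi(c)$ for $s\le1$. On the other cubes, $c_k$ is comparable to $a_Q$. This proves (2.7).

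*Step 2.* Let $X_k=\{c_k>c_{k-1}/2\}$. By (2.6), $\theta_k\lesssim s_{k-1}+f_{k-1}$ on $X_k$.

If a sequence starts at $c$ and at least halves at each step, the sum of its $\psi$-values is $\lesssim\min\{1,c^{p-1}\}$. Hence, pointwise and for every $j$,
$$\sum_{k>j}\psi(c_k)\lesssim1+\sum_{k>j}1_{X_k}\min\{1,c_k^{p-1}\}.$$
Integrate against $\kappa\sigma_j$ and sum over $j$:
$$\kappa\sum_k\int\psi(c_k)\,d\nu_k\lesssim\kappa|\alpha|(\Omega)+\sum_k\int_{X_k}\min\{\kappa,r_k\theta_k^{p-1}\}\,d\nu_k.\tag{2.8}$$
For $x\in Q\in\mathcal Q_k$ we have $\nu_k(Q)\le r_k^{n-1}\theta_k(x)$. So the points where $\theta_k\le Cs_{k-1}$ contribute at most
$$C\kappa\sum_k\sum_{Q\in\mathcal Q_k}r_k^{n-1}\sup_Qs_{k-1}\lesssim\kappa|\alpha|(\Omega)$$
to the last sum in (2.8).

*Step 3.* The other points of $X_k$ lie in the sets
$$X_{k,t}=\{t\le\theta_k<2t,\ \theta_k\le Cf_{k-1}\},\qquad t\in2^{\mathbb Z}.$$
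If $x\in X_{k,t}$, then $B(x,r_k)\subset U_t:=\{M_qf>ct\}$. Moreover $\sum_tt^p|U_t|\lesssim\|f\|_p^p$. Let $I_t=\{k:r_kt^{p-1}\le\kappa\}$.

Covering $X_{k,t}$ by balls centred on a maximal $r_k$-separated subset gives $\nu_k(X_{k,t})\lesssim t|U_t|/r_k$. Therefore
$$\sum_{k\notin I_t}\kappa\,\nu_k(X_{k,t})\lesssim t^p|U_t|.\tag{2.9}$$

Next go through $k\in I_t$ in increasing order. While $X_{k,t}$ is not covered by the balls already chosen, pick an uncovered point $x_i\in X_{k,t}$, set $k_i=k$, and add the ball $B_i=B(x_i,r_k)$. The balls $\frac12B_i$ are disjoint subsets of $U_t$. Put $Y_i=B_i\setminus\bigcup_{l<i}B_l$. The $Y_i$ with $k_i\le k$ cover $X_{k,t}$, and for these
$$\nu_k(Y_i)\le2t\,r_{k_i}^{n-1}+\sum_{k_i\le j<k}\sigma_j(Y_i).$$
Since the $Y_i$ are disjoint, summing geometric series gives
$$\sum_{k\in I_t}r_kt^{p-1}\nu_k(X_{k,t})\lesssim t^p|U_t|+\sum_{j\in I_t}r_jt^{p-1}\sigma_j(\mathbb R^n).\tag{2.10}$$
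For fixed $j$, the sum of $r_jt^{p-1}$ over all $t$ with $j\in I_t$ is $\lesssim\kappa$. Summing (2.9) and (2.10) over $t$ therefore bounds the right side of (2.8) by $CE$. Together with (2.7), this proves the proposition. ∎

### 2.5. Conclusion

If $d(x)>r_k$, then Lemma 2.2(i), (2.2) and (2.5) give
$$o(x,r_k/4)\lesssim M_qf(x)+\theta_k(x)+s_k(x).$$

If $0<d(x)\le r_k$, we use a Whitney cover of $\Omega$ by balls $W$ whose doubles lie in $\Omega$ and have bounded overlap. Since $\Omega$ is Lipschitz, each $W$ meeting $\Omega(x,r_k/4)$ can be joined to one fixed Whitney ball by a chain inside $B(x,Cr_k)$, with $W\subset CW'$ for every $W'$ in the chain. Telescoping the means along these chains gives
$$r_k^n\,o(x,r_k/4)\lesssim\sum_{W\subset B(x,Cr_k)}\int_{2W}|\beta-\langle\beta\rangle_{2W}|.$$
By Lemma 2.2(i), each term is $\lesssim|W|\langle f\rangle_{q,2W}+\operatorname{diam}(W)\,|\alpha|(2W)$. Hölder's inequality now gives $o(x,r_k/4)\lesssim M_qf(x)+b_k(x)$, where
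$$b_k(x)=r_k^{-n}\int_{B(x,Cr_k)\cap\{d\le Cr_k\}}d(y)\,d|\alpha|(y).$$

By Fubini's theorem,
$$\sum_k\int\min\{s_k+b_k,h_k\}^p\,dx\le\sum_k\frac\kappa{r_k}\int(s_k+b_k)\,dx\lesssim\kappa|\alpha|(\Omega).$$
Combining these estimates with Proposition 2.4,
$$\int_\Omega\max_{k\le m}\min\{o(x,r_k/4),h_k\}^p\,dx\lesssim E.$$
Letting $m\to\infty$ yields $\|G\|_p^p\lesssim E$.

Take $\kappa=\|f\|_p^p/|\alpha|(\Omega)$. Lemma 2.1 gives $V$ with
$$|DV|(\Omega)\lesssim|\alpha|(\Omega),\qquad\|\beta-V\|_p\lesssim\|f\|_p.$$
If $f=0$ or $\alpha=0$, let instead $\kappa\to0$ or $\kappa\to\infty$, respectively, and use compactness in $BV$.

For $K=\mathfrak{so}(n)$ take $R=\operatorname{skew}V$. For $K=SO(n)$, the coarea formula gives $t\in(\frac14,\frac12)$ such that $\{\operatorname{dist}(V,K)>t\}$ has perimeter at most $4|DV|(\Omega)$ in $\Omega$. Put $R=I$ on this set. Elsewhere let $R$ be the rotation nearest to $V$, which is a Lipschitz function of $V$. In both cases $|DR|(\Omega)\lesssim|DV|(\Omega)$ and
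$$|R-V|\lesssim\operatorname{dist}(V,K)\le f+|\beta-V|.$$
This proves Theorem A. ∎

## 3. Proof of Theorem B

Let $\mathcal D_k$, $k\in\mathbb Z$, be the half-open dyadic cubes of generation $k$, with side $r_k=2^{-k}$. We write $Q_k(x)$ for the one containing $x$, $\ell(Q)$ for the side of $Q$, and $\widehat Q$ for its parent. Put $U=[0,1)^n$ and fix $1<q<p$.

We use three known facts.

**(F1)** For a Borel set $\Gamma$ and a unit vector $\xi$,
$$\int_{\xi^\perp}\#\big(\Gamma\cap(z+\mathbb R\xi)\big)\,dz\le\mathcal H^{n-1}(\Gamma).$$

**(F2)** (Slicing, [D].) If $u\in GSBD^p(\mathbb R^n)$, then for almost every pair $(x,y)$ with $[x,y]\cap J_u=\emptyset$,
$$|(u(x)-u(y))\cdot(x-y)|\le|x-y|^2\int_0^1|e(u)|(x+t(y-x))\,dt.$$

**(F3)** ([CCS].) If $Q$ is a cube and $u\in GSBD^q(Q)$, there are a set $\omega\subset Q$ with $|\omega|\le C\mathcal H^{n-1}(J_u\cap Q)^{n/(n-1)}$ and an infinitesimal rigid motion $a$ such that
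$$\|\nabla(u-a)\|_{L^q(Q\setminus\omega)}+\ell(Q)^{-1}\|u-a\|_{L^q(Q\setminus\omega)}\le C\|e(u)\|_{L^q(Q)}.$$

We first treat cracks of bounded density, at a finite resolution.

**Proposition 3.1.** *Let $m\in\mathbb N$ and let $\Gamma\subset\overline U$ be a Borel set. Suppose that $\sigma=\mathcal H^{n-1}|_\Gamma$ satisfies*
$$\sigma(B(x,r))\le Mr^{n-1}\quad\text{for all }x\text{ and all }r\ge r_m.\tag{3.1}$$
*Then there are a partition of $U$ into unions $P_j$ of cubes of $\mathcal D_m$ and a set $N\subset U$, with*
$$\sum_j\operatorname{Per}(P_j;\operatorname{int}U)\lesssim\sigma(\mathbb R^n),\qquad|N|\lesssim r_m\sigma(\mathbb R^n),$$
*such that for every $u\in GSBD^p(\mathbb R^n)$ with $J_u\subset\Gamma$ there are $A_j\in\mathfrak{so}(n)$ with*
$$\sum_j\int_{P_j\setminus N}|\nabla u-A_j|^p\lesssim\int|e(u)|^p.$$
*The constants depend only on $n$, $p$ and $M$.*

The proof occupies Sections 3.1–3.4. We choose constants in the order $\eta,\Lambda_1,D,\Lambda$.

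### 3.1. Good cubes and links

Call a dyadic cube $Q$ *good* if $\sigma(5Q)\le\eta\,\ell(Q)^{n-1}$, and *bad* otherwise. Let $N$ be the union of the bad cubes in $U$ of generation at least $m$. Then
$$|N|\lesssim\sum_{k\ge m}r_k\sigma(\mathbb R^n)\lesssim r_m\sigma(\mathbb R^n).$$
By (3.1), for $k\le m$ and $s\ge1$,
$$\text{a ball of radius }sr_k\text{ meets at most }CM\eta^{-1}s^{n-1}\text{ bad cubes of }\mathcal D_k.\tag{3.2}$$

If $\eta$ is small, (F3) and Chebyshev's inequality give for each good $Q$ a set $\omega_Q\subset Q$ and an infinitesimal rigid motion $a_Q$, with gradient $A_Q$, such that
$$|\omega_Q|\le2^{-n-10}|Q|,\qquad|\nabla u-A_Q|+\frac{|u-a_Q|}{\ell(Q)}\lesssim\langle e(u)\rangle_{q,Q}\ \text{ on }Q\setminus\omega_Q.\tag{3.3}$$

Call a pair $(x,y)$ *visible* if $[x,y]\cap\Gamma=\emptyset$. Let $\operatorname{vis}(Q,Q')$ be the fraction of visible pairs in $Q\times Q'$. Two good cubes of generations at most $m$ are *linked* if their generations differ by at most one and
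$$\operatorname{dist}(Q,Q')\le2\Lambda\max\{\ell(Q),\ell(Q')\},\qquad\operatorname{vis}(Q,Q')\ge\tfrac1{100}.$$
Let $\mathsf d$ be the resulting graph distance, which may be infinite. It does not depend on $u$.

For small $\eta$, touching good cubes $Q,Q'$ of the same generation are linked. Indeed, by (F1), the points $x$ for which $[x,x+z]$ meets $\Gamma\cap5Q$ have measure at most $|z|\sigma(5Q)$. Integrating in $z$ gives $1-\operatorname{vis}(Q,Q')\le C(n)\eta$. We now fix $\eta$.

**Lemma 3.2.** *If $Q,Q'$ are linked and lie in a ball $B$ of radius $\lesssim\ell(Q)$, then $|A_Q-A_{Q'}|\lesssim\langle e(u)\rangle_{q,B}$.*

*Proof.* Consider the quadratic polynomial
$$\Pi(x,y)=(a_Q(x)-a_{Q'}(y))\cdot(x-y)=(a_Q-a_{Q'})(x)\cdot(x-y).$$
The visible pairs with $x\notin\omega_Q$ and $y\notin\omega_{Q'}$ fill at least $1/200$ of $Q\times Q'$. For each $t\in[0,1]$, the mean of $|e(u)|(x+t(y-x))$ over $Q\times Q'$ is $\lesssim\langle|e(u)|\rangle_B$. To see this, change variables in $x$ if $t\le1/2$, and in $y$ otherwise.

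By (F2) and (3.3), the mean of $|\Pi|$ over those visible pairs is therefore $\lesssim\ell(Q)^2\langle e(u)\rangle_{q,B}$. For polynomials of bounded degree, the mean modulus over a fixed fraction of a box controls the supremum over the box. Finally, $\partial_{x_j}\partial_{y_i}\Pi=-(A_Q-A_{Q'})_{ij}$. ∎

### 3.2. Trapped and free cubes

Call $Q\in\mathcal D_k$, $k\le m$, *trapped* if, for more than $1/100$ of the pairs $(y,\xi)\in Q\times S^{n-1}$, both segments $[y,y\pm\Lambda r_k\xi]$ meet $\Gamma$. Call $Q$ *free* if it is good and not trapped. The basic packing estimate is
$$\sum_{Q\text{ trapped}}\ell(Q)^{n-1}\le400\Lambda\,\sigma(\mathbb R^n).\tag{3.4}$$

To prove it, consider a line in direction $\xi$ that meets $\Gamma$ in finitely many points. Call the intervals between consecutive points *gaps*. If $y\notin\Gamma$ and both segments from $y$ meet $\Gamma$, then $y$ lies in a gap $I$ with $|I|\le2\Lambda r_k$. For each gap,
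$$\sum_{k:\,2\Lambda r_k\ge|I|}|I|/r_k\le4\Lambda.$$
Integrating over all lines and using (F1) gives (3.4).

**Lemma 3.3.** *There is $\Lambda_1$ such that, for every $D\ge1$ and all sufficiently large $\Lambda$:*

*(i) Each free $Q\in\mathcal D_k$ is linked to a good cube $\pi Q\in\mathcal D_{k-1}$ with $\operatorname{dist}(Q,\pi Q)\le\Lambda_1r_k$.*

*(ii) Among any three free cubes of $\mathcal D_k$ with mutual Euclidean distances at most $300Dr_k$, two have graph distance at most $2$.*

*Proof.* If $Q\in\mathcal D_k$ is free and $s\le\Lambda$, then a fraction at least $0.495$ of the pairs $(y,z)$ with $y\in Q$ and $|z-y|<sr_k$ is visible.

(i) Consider the cubes $Q'\in\mathcal D_{k-1}$ within distance $\Lambda_1r_k$ of $Q$. They cover $B(y,\Lambda_1r_k)$ for every $y\in Q$, and their total volume is $1+O(1/\Lambda_1)$ times the volume of that ball. By (3.2), the fraction of bad ones is $O(1/\Lambda_1)$. For large $\Lambda_1$ and $\Lambda\ge\Lambda_1$, some good $Q'$ therefore has $\operatorname{vis}(Q,Q')>0.4$.

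(ii) Let the cubes be $Q_1,Q_2,Q_3$. Argue in the same way with the cubes $Q'\in\mathcal D_k$ within distance $\Lambda r_k$ of one of them. Since $3\cdot0.495>1.4$, for $\Lambda$ large in terms of $D$ some good $Q'$ satisfies $\sum_i\operatorname{vis}(Q_i,Q')>1.4$. Two of the summands then exceed $0.2$, and the corresponding cubes are linked to $Q'$. ∎

Fix $D\ge10(\Lambda_1+\sqrt n)$ so large that every dyadic cube $Q$ of generation at most $m$ has a good cube of its generation within distance $D\ell(Q)/2$. This is possible by (3.2). Then fix $\Lambda\ge D$ and the map $\pi$. For a free cube $R$ of the same generation as $Q$, and $s\ge D/2$,
$$\operatorname{dist}(R,Q)\le s\,\ell(Q)\quad\Longrightarrow\quad\operatorname{dist}(\pi R,\widehat Q)\le s\,\ell(\widehat Q).\tag{3.5}$$

### 3.3. The estimate along chains

Let $x\in U\setminus N$ and $0\le k_0\le m$. A *chain for $x$* is a sequence of good cubes $R_k\in\mathcal D_k$, $k\ge k_0$, such that:

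- $R_k=Q_k(x)$ for $k\ge m$;
- for $k<m$, the cube $R_k$ is linked to $R_{k+1}$ and $\operatorname{dist}(R_k,Q_k(x))\le Dr_k$.

**Lemma 3.4.** *There is a function $g\ge M_qe(u)$ with $\|g\|_p\lesssim\|e(u)\|_p$ such that, for almost every $x\in U\setminus N$ and every chain for $x$,*
$$|\nabla u(x)-A_{R_{k_0}}|\lesssim g(x).$$

*Proof.* Put $L=100\Lambda$ and $e_k(x)=\langle e(u)\rangle_{q,B(x,Lr_k)}$. Note that $e_k\lesssim e_{k-1}$.

Let $\mathcal B$ consist of the dyadic cubes $Q\subset U$ of generation at most $m$ with $\sigma(LQ)>\eta\,\ell(Q)^{n-1}$. By (3.1), those of generation $k$ inside a dyadic cube $Q'$ have total volume $\lesssim r_k\ell(Q')^{n-1}$. Hence $\mathcal B$ satisfies the Carleson condition
$$\sum_{Q\in\mathcal B,\ Q\subset Q'}|Q|\lesssim|Q'|.$$

Build a family $\mathcal S$ recursively, starting with $U$. The successors of $Q\in\mathcal S$ are the maximal proper dyadic subcubes $Q'$ such that either $Q'\in\mathcal B$, or $Q$ is good and $|Q'\cap\omega_Q|>|Q'|/2$. Then $\mathcal B\subset\mathcal S$. The successors of $Q$ outside $\mathcal B$ fill at most half of $Q$, so $\mathcal S$ also satisfies the Carleson condition.

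Call $k$ *marked* for $x$ if $Q_k(x)\in\mathcal S$. Almost every $x$ has finitely many marked generations. Define
$$g(x)=M_qe(u)(x)+\sum_{k\text{ marked}}e_{k-1}(x).$$
The sum is at most $C\sum_{Q\in\mathcal S}\langle M_qe(u)\rangle_Q1_Q$. Duality and the Carleson embedding theorem give $\|g\|_p\lesssim\|e(u)\|_p$.

Fix $x$ and a chain for $x$. By Lemma 3.2 for $k<m$, and by (3.3) for $k\ge m$,
$$|A_{R_k}-A_{R_{k+1}}|\lesssim e_k(x).\tag{3.6}$$

Let $i<j$ be consecutive marked generations, where $j=\infty$ if $i$ is the last one. Suppose $j>i+1$, and let $i\le k<j$. If $k\ge m$, then $Q_k(x)$ is good because $x\notin N$. If $k<m$, then $Q_k(x)$ or $Q_{k+1}(x)$ lies outside $\mathcal B$, so all cubes of $\mathcal D_k$ within distance $Dr_k$ of $Q_k(x)$ are good.

In either case, if $k\ge k_0$, then $R_k$ is joined to $Q_k(x)$ by at most $D+1$ steps between touching good cubes. Moreover $Q_i(x)$ is good, and $\omega_{Q_i(x)}$ fills at most half of $Q_k(x)$. Lemma 3.2 and (3.3) give
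$$|A_{R_k}-A_{Q_i(x)}|\lesssim e_k(x)+e_i(x)\qquad(\max\{i,k_0\}\le k<j).\tag{3.7}$$

If $j=\infty$, Lebesgue differentiation shows that $x\notin\omega_{Q_i(x)}$, apart from a null set. Thus $|\nabla u(x)-A_{Q_i(x)}|\lesssim e_i(x)$.

Now telescope. Use (3.7) at $k=\max\{i,k_0\}$ and, if $j<\infty$, at $k=j-1$. Use (3.6) to pass from $j-1$ to $j$. The errors sum to at most $Cg(x)$. ∎

### 3.4. The partition

Let $\mathcal T$ consist of $U$, the dyadic cubes $Q\subset U$ within distance $100D\ell(Q)$ of a trapped cube of their generation, and the children of the latter cubes. Only generations up to $m$ are included. By (3.4),
$$\sum_{T\in\mathcal T\setminus\{U\}}\ell(T)^{n-1}\lesssim\sigma(\mathbb R^n).\tag{3.8}$$
For $T\in\mathcal T$, let $S_T$ be $T$ minus all smaller cubes of $\mathcal T$. These sets partition $U$, and their total perimeter in $\operatorname{int}U$ is $\lesssim\sigma(\mathbb R^n)$.

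Call a set $P$ *admissible* if, for every $u$ as in Proposition 3.1, there is $A\in\mathfrak{so}(n)$ with $|\nabla u-A|\lesssim g$ almost everywhere on $P\setminus N$. By Lemma 3.4, every cube of $\mathcal D_m$ in $U$ is admissible. In view of (3.8), it suffices to split each $S_T$ into admissible sets with additional perimeter
$$\lesssim\min\{\ell(T)^{n-1},\sigma(\mathbb R^n)\}.\tag{3.9}$$

Fix $T$ of generation less than $m$ with $S_T\ne\emptyset$. A *tree cube* is a dyadic cube $Q\subset T$ of generation at most $m$ that meets $S_T$. By construction, every good cube of the generation of $Q$ within distance $100D\ell(Q)$ of $Q$ is free.

Let $\mathcal N(Q)$ be the set of good cubes of the generation of $Q$ within distance $D\ell(Q)$ of $Q$. It is nonempty. By (3.5), $\pi\mathcal N(Q)\subset\mathcal N(\widehat Q)$.

For $x\in(Q\cap S_T)\setminus N$, iterating $\pi$ from $Q_m(x)$ produces a chain that reaches $\mathcal N(Q)$. Lemmas 3.2 and 3.4 therefore show:
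$$\text{if }\operatorname{diam}_{\mathsf d}\mathcal N(Q)\le10D+8,\text{ then }Q\cap S_T\text{ is admissible.}\tag{3.10}$$

**Split cubes.** Call a tree cube $Q$ *split* if $\operatorname{diam}_{\mathsf d}\mathcal N(Q)>10D$. In that case choose two members at graph distance greater than $10D$. By Lemma 3.3(ii), every member is within graph distance $2$ of exactly one of them. So $\mathcal N(Q)$ consists of two *clusters*, each of diameter at most $4$, at graph distance greater than $10D-4$ from each other.

A split cube $Q$ has a bad cube of its generation within distance $D\ell(Q)$. Otherwise, steps between touching cubes would give $\operatorname{diam}_{\mathsf d}\mathcal N(Q)\le2D+2$. Hence
$$\sigma(B(x,2D\ell(Q)))>\eta\,\ell(Q)^{n-1}\quad\text{if }Q\text{ is split and }x\in Q.\tag{3.11}$$

If $T$ is not split, then $S_T$ is admissible by (3.10). So assume that $T$ is split, and label its two clusters $+$ and $-$. For any tree cube $Q$, give each $R\in\mathcal N(Q)$ the label of its iterated $\pi$-image in $\mathcal N(T)$.

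If $Q$ and all its ancestors up to $T$ are split, then the clusters of $\mathcal N(Q)$ are exactly its two label classes. This follows by induction, since $\pi$ changes graph distances by at most $2$. It therefore maps each cluster into one cluster, and different clusters into different clusters.

**Stopping cubes.** These are the maximal tree cubes that are not split or that belong to $\mathcal D_m$. They cover $S_T$, and all their proper ancestors in $T$ are split. A stopping cube $Q$ has *type $\pm$* if $\mathcal N(Q)$ carries only the label $\pm$. Otherwise it is *mixed*.

Stopping cubes of opposite types do not touch. To see this, let $Q,Q'$ be touching stopping cubes with $\ell(Q')\le\ell(Q)$. Choose $R\in\mathcal N(Q')$ within distance $D\ell(Q')/2$ of $Q'$. By (3.5), its iterated image in the generation of $Q$ lies within distance $D\ell(Q)/2$ of the ancestor of $Q'$ in that generation. That ancestor touches $Q$, so the image belongs to $\mathcal N(Q)$. Thus $\mathcal N(Q)$ and $\mathcal N(Q')$ share a label.

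**Mixed cubes.** For a mixed cube $Q$, let $B_Q$ be the concentric ball of radius $4D\ell(Q)$. By (3.11) applied to $\widehat Q$, we have $\sigma(B_Q)\ge\eta\,\ell(Q)^{n-1}$.

By Vitali's lemma, select mixed cubes with disjoint balls $B_Q$ such that every mixed cube lies in $3B_Q$ for a selected $Q$ at least as large. By (3.1),
$$\sum_{Q\text{ selected}}\ell(Q)^{n-1}\lesssim\min\{\ell(T)^{n-1},\sigma(\mathbb R^n)\}.\tag{3.12}$$
For each selected $Q$, call the tree cubes of its generation that meet $3B_Q$ *patches*. The patches cover all mixed cubes. By (3.12), their total perimeter satisfies (3.9).

We claim that $Q^*\cap S_T$ is admissible for every patch $Q^*$. This is clear in generation $m$. Otherwise, the corresponding selected cube $Q$ is not split, so there are $R_+,R_-\in\mathcal N(Q)$ with opposite labels and $\mathsf d(R_+,R_-)\le10D$. Their images lie in different clusters of $\mathcal N(\widehat Q)$, so $\mathsf d(\pi R_+,\pi R_-)>2$.

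Let $R\in\mathcal N(Q^*)$. By (3.5), $\operatorname{dist}(\pi R,\widehat Q)\le14D\ell(\widehat Q)$, so $\pi R$ is free. Lemma 3.3(ii), applied to $\pi R,\pi R_+,\pi R_-$, shows that $R$ is within graph distance $4$ of $R_+$ or $R_-$. Hence $\operatorname{diam}_{\mathsf d}\mathcal N(Q^*)\le10D+8$, and (3.10) proves the claim.

**The pieces.** Split $S_T$ into its intersections with the maximal patches and two further sets $P_+$ and $P_-$. Here $P_\pm$ is the part of $S_T$ outside the patches that is covered by stopping cubes of type $\pm$.

The chain of any $x\in P_\pm\setminus N$ reaches the $\pm$ cluster of $\mathcal N(T)$. So $P_\pm$ is admissible by Lemmas 3.2 and 3.4. Since opposite types do not touch, the boundaries of $P_\pm$ lie in $\partial S_T$ and the boundaries of the patches. This proves (3.9), and with it Proposition 3.1. ∎

### 3.5. Arbitrary cracks

After translation and scaling, assume $\overline\Omega\subset\operatorname{int}U$. Put $\Gamma=J\cup\partial\Omega$ and extend $u$ by zero. Almost every line in any given direction meets $\Gamma$ finitely often. By slicing, the extension belongs to $GSBD^p(\mathbb R^n)$ and has jump set in $\Gamma$.

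Fix $m\ge1$. Define weights on the dyadic cubes in $U$, from generation $m$ upwards. For $Q\in\mathcal D_m$, let $w(Q)=\mathcal H^{n-1}(\Gamma\cap Q)$. Once $w(Q)$ is defined, call $Q$ *heavy* if $w(Q)>2\ell(Q)^{n-1}$, and put
$$w'(Q)=\begin{cases}\ell(Q)^{n-1}&\text{if }Q\text{ is heavy},\\ w(Q)&\text{otherwise}.\end{cases}$$
For a cube of generation less than $m$, let $w(Q)$ be the sum of $w'$ over its children. Then $w(Q)\le4\ell(Q)^{n-1}$ for such cubes. Telescoping gives
$$\sum_{Q\text{ heavy}}\ell(Q)^{n-1}\le\sum_Q\big(w(Q)-w'(Q)\big)\le\mathcal H^{n-1}(\Gamma).\tag{3.13}$$

Let $Z$ be a heavy cube or $U$. Let $E_Z$ be $Z$ minus all smaller heavy cubes, and put
$$\Gamma_Z=(\Gamma\cap E_Z)\cup(\partial E_Z\cap\operatorname{int}U).$$
The sets $E_Z$ partition $U$. By (3.13), $\sum_Z\mathcal H^{n-1}(\Gamma_Z)\lesssim\mathcal H^{n-1}(\Gamma)$. The function $u1_{E_Z}$ belongs to $GSBD^p(\mathbb R^n)$, has jump set in $\Gamma_Z$, and has strain $e(u)1_{E_Z}$.

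If $Z\notin\mathcal D_m$, then $\Gamma_Z$ satisfies (3.1) with $M=M(n)$. Indeed, let $Q\subset Z$ be a dyadic cube of generation at most $m$ that lies in no heavy cube smaller than $Z$. Summing over the maximal heavy cubes $Z'\subsetneq Q$,
$$\mathcal H^{n-1}(\Gamma\cap E_Z\cap Q)+\sum_{Z'}\ell(Z')^{n-1}=w(Q)\le4\ell(Q)^{n-1}.$$
In a ball of radius $r\ge r_m$, this controls $\Gamma\cap E_Z$ and the boundaries of the maximal removed cubes of side less than $r/2$. Only boundedly many larger ones meet the ball. Each of these, and $\partial Z$, contributes at most $Cr^{n-1}$.

Apply Proposition 3.1 to each such $\Gamma_Z$ and to the functions $u1_{E_Z}$, and intersect the resulting partition with $E_Z$. Keep each heavy cube of $\mathcal D_m$ as one piece, and add it to the exceptional set. We obtain a partition $(P_j^m)$ of $U$ and a set $N_m$, both independent of $u$, with
$$\sum_j\operatorname{Per}(P_j^m;\operatorname{int}U)\lesssim\mathcal H^{n-1}(\Gamma),\qquad|N_m|\lesssim2^{-m}\mathcal H^{n-1}(\Gamma).$$
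For every $u$ there are skew matrices $A_j^m$ with
$$\sum_j\int_{P_j^m\setminus N_m}|\nabla u-A_j^m|^p\lesssim\int|e(u)|^p.\tag{3.14}$$

Order the pieces by decreasing volume. By compactness of Caccioppoli partitions [AFP, Theorem 4.19], a subsequence converges in measure to a partition $(P_j)$ with the same perimeter bound. This limit does not depend on $u$.

Now fix $u$. If $|P_j|>0$, then (3.14) shows that $(A_j^m)_m$ is bounded along this subsequence, since $\nabla u$ is finite almost everywhere. A diagonal argument and Fatou's lemma give (1.3). Intersecting the pieces with $\Omega$ adds at most $C\mathcal H^{n-1}(\partial\Omega)$ to the total perimeter. This proves Theorem B. ∎

### 3.6. Proof of Corollary C

Put $H=\mathcal H^{n-1}(J_u\cup\partial\Omega)$. Suppose first that $u\in SBV^p\cap L^\infty$. With the partition of Theorem B, the components of $v_0=u-\sum_j(A_jx)1_{P_j}$ belong to $GSBV$, and
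$$\|\nabla v_0\|_p\lesssim\|e(u)\|_p,\qquad\mathcal H^{n-1}(J_{v_0})\lesssim H.$$
The piecewise Poincaré inequality [F, Theorem 2.3] holds in every dimension. It gives a function $b$, piecewise constant on a partition of total perimeter $\lesssim H$, such that $v_0-b\in SBV$ and $\|v_0-b\|_\infty\lesssim\|\nabla v_0\|_1/H$. Take $v=v_0-b$ and the common refinement of the two partitions.

For general $u$, [CC] provides $u_k\in SBV^p\cap L^\infty$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\mathcal H^{n-1}(J_{u_k}\triangle J_u)\to0$. Along a subsequence the corresponding partitions converge, and the functions $v_k$ converge by Ambrosio's compactness theorem [AFP, Theorem 4.8]. On each limit piece of positive measure, the limit of $u_k-v_k$ is an infinitesimal rigid motion. The bounds pass to the limit by lower semicontinuity. ∎
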